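\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\E{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\aut{\mathrm{aut}}
\def\Map{\mathrm{Map}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}
\title{Integral realization of group actions on the homology of CW-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which graded $\Z G$-modules occur, through a given degree, as the homology of a simply-connected CW-complex whose group of self-homotopy equivalences is $G$. For an arbitrary group $G$, and without inverting any prime, we realize permutation modules in any degrees and all modules without $2$-torsion in the stable range. In that range we give a necessary and sufficient condition for arbitrary modules, and show that it can fail. The same method shows that every connected space with finitely many nonzero homotopy groups is a classifying space $B\aut(X)$. We also prove that every finite group is the group of self-homotopy equivalences of a finite CW-complex of arbitrarily high connectivity.
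\end{abstract}

\maketitle

\section{Introduction}

Kahn \cite{DK} asked which groups occur as the group $\E(X)$ of self-homotopy equivalences of a simply-connected space, and Steenrod asked which $\Z G$-modules occur as the homology of a Moore space with $G$-action. Costoya, Gomes and Viruel \cite{CGV1} combined the two problems.

\begin{question}\label{qu}
Given a group $G$ and a graded $\Z G$-module $M$, when is there a space $X$ with an isomorphism $\E(X)\cong G$ under which $H_*(X;\Z)$ is isomorphic to $M$?
\end{question}

Using finite topological spaces, they treated finite groups and finitely generated permutation modules. Among simply-connected CW-complexes the homology in all degrees can determine $\E(X)$, as it does for a sphere. For this reason Bai, Liu and Yang \cite{BLY}, building on work of Benkhalifa \cite{MB}, prescribed it in finitely many degrees. Their main theorem applies to any group $G$ and any permutation $RG$-modules $M_1,\dots,M_k$, where $R\subset\Q$ is a subring in which all primes up to $20n^3-33n^2+8n+4$ are invertible for some $n\geq 3k+5$. It realizes $M_i$ in degree $k(8n^2-2n-2)+i+1$ of the $R$-localization $X_R$ of a finite-dimensional complex, with $\E(X_R)\cong G$.

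We remove the localization and the restriction on the degrees, and we go beyond permutation modules. By a {\it permutation module} we mean a direct sum of modules $C\otimes\Z[V]$, with $C$ an abelian group and $V$ a $G$-set. This includes the permutation $RG$-modules for every $R$.

\begin{theorem}\label{main}
Let $G$ be an arbitrary group, let $N\geq2$, and let $M=\bigoplus_{i\geq2}M_i$ be a graded $\Z G$-module. Assume one of the following:
\begin{enumerate}
\item[(a)] every $M_i$ is a permutation module;
\item[(b)] $M$ has no element of order $2$, and is concentrated in degrees $n,\dots,2n-2$ for some $n\geq3$;
\item[(c)] $M_i=0$ for $i<N-1$.
\end{enumerate}
Then there is a simply-connected CW-complex $X$ such that
\begin{enumerate}
\item $\E(X)\cong G$;
\item under this isomorphism, $H_i(X;\Z)\cong M_i$ as $\Z G$-modules for $2\leq i\leq N$.
\end{enumerate}
If $G$ is finite and the $M_i$ are finitely generated, then $X$ can be taken of finite type.
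\end{theorem}

For instance, any $k$ modules over $\Z[\frac12]G$ occur as the first $k$ homology groups $H_n,\dots,H_{n+k-1}$ of an $(n-1)$-connected complex with $\E(X)\cong G$, for every $n\geq\max\{3,k+1\}$. Call $M$ {\it $N$-realizable} if there is a simply-connected $X$ satisfying (1) and (2). In the range of (b), the obvious necessary condition turns out to be the only one.

\begin{theorem}\label{crit}
Let $N\geq n\geq2$, and let $M$ be any graded $\Z G$-module concentrated in degrees $n,\dots,2n-2$.
\begin{enumerate}
\item $M$ is $N$-realizable if and only if there are a simply-connected space $Y$ and a homomorphism $G\to\E(Y)$ with $H_i(Y;\Z)\cong M_i$ as $\Z G$-modules for $2\leq i\leq N$.
\item For $G=(\Z/2)^2$ there is a module of order $64$ which, placed in any single degree $n\geq3$, is not $(n+2)$-realizable.
\end{enumerate}
\end{theorem}

So the hypothesis on $2$-torsion in (b) cannot be dropped, and the two arbitrary modules in (c) cannot be replaced by three. Note that $G$ is only required to act on $Y$ up to homotopy. Strict actions are more restrictive, by Carlsson's counterexample to Steenrod's problem \cite{Ca}.

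Both theorems come from one general result. Write $P_N$ for the $N$-th Postnikov section and $\aut(X)$ for the monoid of self-homotopy equivalences. For a map $Y\to D$, write $\aut_D(Y)$ for the monoid of self-equivalences of $Y$ over $D$, that is, the homotopy fiber of $\aut(Y)\to\Map(Y,D)$.

\begin{theorem}\label{rigid}
Let $N\geq2$ and let $Y\to D$ be a map, where $Y$ is simply-connected, $D$ is connected, and both have trivial homotopy groups above degree $N$. Then there are a simply-connected CW-complex $X$ with $P_NX\simeq Y$ and an equivalence of monoids
$$\aut_D(Y)\xrightarrow{\ \simeq\ }\aut(X)$$
whose composite with $P_N:\aut(X)\to\aut(Y)$ is the forgetful map. If $\pi_1D$ is finite and the homotopy groups of $Y$ and $D$ are finitely generated, then $X$ can be taken of finite type.
\end{theorem}

\begin{corollary}\label{co}
Let $N\geq 2$.
\begin{enumerate}
\item For any group $G$ and any $\Z G$-modules $M_2,\dots,M_N$, there is a simply-connected CW-complex $X$ with $\aut(X)\simeq G$ and $\pi_i(X)\cong M_i$ as $\Z G$-modules for $2\leq i\leq N$.
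\item Every connected space with finitely many nonzero homotopy groups is weakly equivalent to $B\aut(X)$ for some $N$-connected CW-complex $X$.
\end{enumerate}
\end{corollary}

Part (1) answers the question of Costoya and Viruel \cite{CV1} on realizing group actions on homotopy groups of simply-connected spaces. They settled the case of faithful finitely generated $\Q G$-modules with $G$ finite. Finitely generated $\Z G$-modules with $G$ finite were treated in \cite{CGV2} by means of finite topological spaces. Part (2) concerns an integral analogue of Schlessinger's question in rational homotopy theory; see \cite{BLZ,LS}.

Our last result is on Kahn's problem for finite complexes. Finite groups were realized by rational spaces in \cite{CV0}, and by localizations of finite complexes in \cite{BLY}. Oka \cite{Oka} realized certain cyclic groups by finite complexes themselves. We do this for all finite groups.

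\begin{theorem}\label{fin}
For every group $G$ and every prime $p\geq7$, there is a $(2p-3)$-connected CW-complex $X$ of dimension at most $10p-5$, with $p$-primary reduced homology, such that $\E(X)\cong G$. If $G$ is finite, then $X$ can be taken to be a finite complex.
\end{theorem}

\begin{remark}
The spaces in Theorems \ref{main}--\ref{rigid} are limits of infinite Postnikov towers. Thus these theorems do not retain the finite-dimensionality obtained in \cite{BLY}, while Theorem \ref{fin} retains it but does not prescribe modules. We do not know whether $X$ can be finite-dimensional in Theorem \ref{main}, nor whether Theorem \ref{crit}\,(1) holds for all graded modules.
\end{remark}

Section 2 fixes notation. In Section 3 we prove a vanishing result for spaces of sections, modelled on the Sullivan conjecture \cite{Mi} but independent of it. Section 4 uses it to construct high Postnikov stages which record a triangulation of the lower ones. In Section 5 we show that unwanted self-equivalences do not extend over these stages, iterate the construction, and prove the results above.

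\section{Preliminaries}

We work in the $\infty$-category of spaces \cite{Lu}. Fibers, cofibers, pullbacks, limits and colimits are homotopy ones, and spaces are replaced by CW-complexes when necessary. The Borel construction of a $G$-space $E$ is denoted by $E_{hG}$. A space $E$ is {\it $N$-truncated} if $\pi_iE=0$ for $i>N$; in this case $\Map(P_NY,E)\simeq\Map(Y,E)$ for every $Y$.

A {\it local system} $Q$ on a space $Z$ is a functor from $Z$ to spaces, pointed spaces, spectra, or the derived $\infty$-category of chain complexes. For a map $Z'\to Z$, the limit of $Q$ over $Z'$ is the object of sections $\Gamma(Z';Q)$. If $Q\to Q'$ is $c$-connected on every value and $\dim Z'=d$, then $\Gamma(Z';Q)\to\Gamma(Z';Q')$ is $(c-d)$-connected.

A class $z\in H^d(Z;\Z)$ is a map $\Z\to\Sigma^d\Z$ of constant systems. It therefore gives a natural map $\cL\to\Sigma^d\cL$ for every local system $\cL$ of chain complexes. We say that $z$ {\it kills} $\cL$ if this map is null.

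\begin{lemma}\label{kill}
\begin{enumerate}
\item Let $\cL'\to\cL\to\cL''$ be a cofiber sequence. If $z'$ kills $\cL'$ and $z''$ kills $\cL''$, then $z'z''$ kills $\cL$.
\item If $u:U\to Z$ satisfies $u^*z=0$, then $z$ kills the system $u_!\Z$ of chains on the fibers of $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the action of $z''$ on $\cL$ factors through a shift of $\cL'$, and the action of $z'$ is natural. In (2), the projection formula identifies the action of $z$ with $u_!(u^*z)$.
\end{proof}

\begin{definition}
A tower $\Theta_0\leftarrow\Theta_1\leftarrow\cdots$ of pointed spaces is {\it null} if for all $i,k\geq0$ there is $k'\geq k$ such that $\pi_i\Theta_{k'}\to\pi_i\Theta_k$ is trivial.
\end{definition}

By the exact homotopy sequence, the middle term of a fiber sequence of towers is null whenever the outer two are. We also need the Taylor tower of the identity functor.

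\begin{theorem}[\cite{G2,G3,Jo}]\label{good}
For pointed simply-connected spaces $Q$ there is a natural tower $\cdots\to\mathcal P_2Q\to\mathcal P_1Q\to\mathcal P_0Q=*$ under $Q$ such that the connectivity of $Q\to\mathcal P_rQ$ tends to infinity. The fiber of $\mathcal P_rQ\to\mathcal P_{r-1}Q$ is naturally
$$\Omega^\infty(\partial_r\wedge Q^{\wedge r})_{h\Sigma_r},$$
where $\partial_r$ is a bounded below spectrum with $\Sigma_r$-action, independent of $Q$.
\end{theorem}

\section{Sections over products of spheres}

Fix $m\geq2$ and a finite nonempty product $T$ of copies of $S^m$, of dimension $q$. Put $Z_k=T^k$ and $Z=\bigcup_kZ_k$. For a finite nonempty set $I$ of positive integers, let
$$z_I:Z\longrightarrow T^I\longrightarrow S^{q|I|}$$
be the projection followed by the collapse onto the top cell. We use the same symbol for the resulting cohomology class, so that $z_{I\sqcup I'}=\pm z_Iz_{I'}$.

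A local system of chain complexes on $Z$, or on $Z\times BH$ for a group $H$, is {\it nilpotent of order $c$} if it is killed by every $z_I$ with $|I|=c$. Nilpotence is preserved by shifts, by tensoring with any local system, and by induction and homotopy orbits in the variable $H$. By Lemma \ref{kill}\,(1), it is also preserved by extensions.

\begin{lemma}\label{pow}
If $\cL$ is nilpotent on $Z$, then $\cL^{\otimes r}$ is nilpotent on $Z\times B\Sigma_r$ for all $r\geq1$.
\end{lemma}
\begin{proof}
We use induction on $r$, the case $r=1$ being the hypothesis. Let $\cL$ have order $c$, let $|I|=c$ and put $d=qc$. Let $\nu$ be the orthogonal complement of the diagonal in the $\Sigma_r$-representation $(\mathbb R^d)^r$, and $S(\nu)$ its unit sphere.

The map $z_I:Z\to S^d$ is a map $S^0\to S^d$ of constant systems of pointed spaces. Its action on $\cL$ is obtained by taking reduced chains and tensoring with $\cL$. This action is null, so its $r$-th tensor power is null on $Z\times B\Sigma_r$. On the other hand, the $r$-th smash power of $z_I$ is $z_I$ followed by the diagonal $S^d\to(S^d)^{\wedge r}=S^d\wedge S^\nu$. Hence the composite
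$$\cL^{\otimes r}\xrightarrow{\ z_I\ }\Sigma^d\cL^{\otimes r}\longrightarrow\Sigma^d\cL^{\otimes r}\otimes\widetilde C_*(S^\nu)$$
is null. By the cofiber sequence $S(\nu)_+\to S^0\to S^\nu$, the first map factors through $\Sigma^d\cL^{\otimes r}\otimes C_*(S(\nu))$.

The sphere $S(\nu)$ is a finite $\Sigma_r$-complex whose isotropy groups are conjugate to subgroups $H=\Sigma_{r_1}\times\dots\times\Sigma_{r_t}$ with all $r_i<r$. For such $H$, the system $\cL^{\otimes r}\otimes\Z[\Sigma_r/H]$ is induced from $\cL^{\otimes r_1}\otimes\dots\otimes\cL^{\otimes r_t}$, so it is nilpotent by the inductive hypothesis. Thus $\cL^{\otimes r}\otimes C_*(S(\nu))$ is nilpotent of some order $c'$, and $\cL^{\otimes r}$ is nilpotent of order $c+c'$.
\end{proof}

\begin{lemma}\label{lin}
Let $\cL$ be nilpotent of order $c$, and suppose that its values have no homology below degree $b$. Then the restriction
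$$H_i\Gamma(Z_{k+ct};\cL)\longrightarrow H_i\Gamma(Z_k;\cL)$$
is zero whenever $b+t(m-1)>i+qk$.
\end{lemma}
\begin{proof}
We prove this by induction on $t$, for systems defined on $Z_{k+ct}$ and killed by those $z_I$ with $|I|=c$ and $I\subset\{1,\dots,k+ct\}$. For $t=0$ the group vanishes, since $\dim Z_k=qk$.

For $t>0$, write $Z_{k+ct}=Z'\times\Pi$ with $\Pi=T^c$ of dimension $d=qc$. Let $\Pi'\subset\Pi$ be the complement of the top cell, which has dimension $d-m$. Taking sections in the second variable gives a fiber sequence of systems on $Z'$,
$$\Sigma^{-d}\cL|_{Z'}\xrightarrow{\ \iota\ }\Gamma(\Pi;\cL)\longrightarrow\Gamma(\Pi';\cL).$$
The top class of $\Pi$ is supported on the top cell. Hence it acts on $\Gamma(\Pi;\cL)$ as the restriction $\Gamma(\Pi;\cL)\to\cL|_{Z'}$ followed by $\Sigma^d\iota$. This action is null, so the restriction factors through
$$\cL'=\Sigma^{d-1}\Gamma(\Pi';\cL).$$
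The system $\cL'$ on $Z'$ is again nilpotent of order $c$, and its values have no homology below degree $b+m-1$. By induction, $H_i\Gamma(Z';\cL')\to H_i\Gamma(Z_k;\cL')$ is zero. The map in the statement factors through this one.
\end{proof}

\begin{lemma}\label{van}
Let $Q$ be a local system of pointed simply-connected spaces on $Z$ such that $\widetilde C_*(Q)$ is nilpotent. Then the tower $\{\Gamma(Z_k;Q)\}_k$ is null.
\end{lemma}
\begin{proof}
Call a system of pointed spaces {\it negligible} if its tower of sections is null. This property is closed under extensions. Moreover, $Q$ is negligible if for every $c$ it admits a $c$-connected map to a negligible system $Q'$, because $\pi_i\Gamma(Z_k;Q)\to\pi_i\Gamma(Z_k;Q')$ is injective once $c>i+qk$.

By Theorem \ref{good}, it is therefore enough to treat $\Omega^\infty(\partial_r\wedge Q^{\wedge r})_{h\Sigma_r}$. Applying the same two observations to the Postnikov tower of $\partial_r$, we may replace $\partial_r$ by a shift of an Eilenberg--MacLane spectrum $H\pi$, for a $\Z\Sigma_r$-module $\pi$. The resulting system of spectra underlies a shift of the system of chain complexes
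$$\big(\pi\otimes\widetilde C_*(Q)^{\otimes r}\big)_{h\Sigma_r}.$$
This is bounded below, and nilpotent by Lemma \ref{pow}. Lemma \ref{lin} finishes the proof.
\end{proof}

\section{From simplicial complexes to Postnikov stages}

Fix $N\geq2$ and put $m=2N+2$. Let $h:J\to K$ be a simplicial map between simply-connected simplicial complexes of dimension at most $N+1$, and let $V$ be the vertex set of $K$. For $0\leq k\leq\infty$, let $[k]$ be the set of positive integers at most $k$. Put
$$\Lambda_k=V\times[k],\qquad W_k=K(\Z[\Lambda_k],m),\qquad Z_k^\sigma=(S^m)^{\sigma\times[k]}$$
for a simplex $\sigma\subset V$, where infinite products are weak products. Using the inclusions of factors, we form the colimits over the posets of nonempty simplices
$$U_k=\colim_{\sigma\in K}Z_k^\sigma,\qquad S_k=\colim_{\lambda\in J}Z_k^{h(\lambda)}.$$
Thus $U_k$ is a polyhedral product \cite{BBCG} with the empty simplex left out. Its standard model is glued from pieces $Z_k^{\tau_0}\times\Delta^t$, one for each chain $\tau_0\subsetneq\dots\subsetneq\tau_t$ in $K$, and similarly for $S_k$.

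There are evident maps
$$S_k\xrightarrow{\ \phi_0\ }U_k\xrightarrow{\ u\ }W_k,$$
where $u$ sends the sphere indexed by an element of $\Lambda_k$ to the corresponding generator of $\pi_mW_k$. The map $u$ is surjective on $\pi_m$ and is equivariant for automorphisms of $K$. The spaces $U_k$ and $S_k$ retract onto $U_0=|K|$ and $S_0=|J|$, and are obtained from them by attaching cells of dimension at least $m$. The $m$-cells are attached trivially. Restriction and retraction define
$$\theta:\Map(S_k,U_k)\longrightarrow\Map(|J|,|K|),\qquad\theta(\phi_0)\simeq|h|.$$

\begin{lemma}\label{dec}
There is a finite $k\geq1$ with the following properties.
\begin{enumerate}
\item If $\phi:S_k\to U_k$ is such that $u\phi$ and $u\phi_0$ agree on $\pi_m$, then $\theta(\phi)\simeq|h|$.
\item The map $\theta$ is trivial on $\pi_i(\Map(S_k,U_k),\phi_0)$ for $1\leq i\leq N$.
\end{enumerate}
\end{lemma}
\begin{proof}
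For $\sigma\in K$, put $U^\sigma=\colim_{\tau\supset\sigma}Z_\infty^\tau$. Let $D_\sigma\subset|K|$ be the nerve of the poset $\{\tau\supset\sigma\}$, which is contractible. Let $F$ and $F^\sigma$ be the local systems of fibers of $U_\infty\to W_\infty$ and $U^\sigma\to W_\infty$, and put $Q_\sigma=F/F^\sigma$. The values of $F$ are simply-connected and those of $F^\sigma$ are connected, so $Q_\sigma$ is a system of pointed simply-connected spaces. It is contravariant in $\sigma$, and the retraction onto $|K|$ gives a natural pointed map from $Q_\sigma$ to the constant system $|K|/D_\sigma$. Set
$$\Theta_k=\lim_{\lambda\in J}\Gamma\big(Z_k^{h(\lambda)};Q_{h(\lambda)}\big).$$

{\bf Step 1}: {\it the tower $\{\Theta_k\}$ is null.}

Filter $\widetilde C_*(Q_\sigma)$ by the length of the chains $\tau_0\subsetneq\dots\subsetneq\tau_t$. There are at most $N+2$ layers. Each is a direct sum of shifts of systems $(u_\tau)_!\Z$, where $u_\tau:Z_\infty^\tau\to W_\infty$ and $\tau\not\supset\sigma$. Let $x_{v,a}\in H^m(W_\infty;\Z)$ be the coordinate class of $(v,a)\in\Lambda_\infty$. It vanishes on $Z_\infty^\tau$ when $v\notin\tau$. By Lemma \ref{kill}\,(2), the class $\prod_{v\in\sigma}x_{v,a}$ kills every layer, for every $a$.

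Now identify $Z_\infty^\sigma$ with the space $Z$ of Section 3 for $T=(S^m)^\sigma$. The class above restricts to $\pm z_{\{a\}}$. So the restriction of $\widetilde C_*(Q_\sigma)$ is nilpotent of order $N+2$, and $\{\Gamma(Z_k^\sigma;Q_\sigma)\}_k$ is null by Lemma \ref{van}.

The indices $k'$ in the definition of a null tower can be chosen independently of $\sigma$. To see this, order the vertices of each simplex, so that the $Q_\sigma$ with $\sigma$ of a given dimension become systems on the same $Z$. Their wedge again satisfies the hypothesis of Lemma \ref{van}, and each $Q_\sigma$ is a retract of it.

Finally, the nerve of the poset $J$ has dimension at most $N+1$. Its skeleta exhibit $\{\Theta_k\}$ as a finite iterated extension of products of towers $\{\Omega^t\Gamma(Z_k^\sigma;Q_\sigma)\}_k$. These products are null by the uniformity just proved, and hence so is $\{\Theta_k\}$.

{\bf Step 2}: {\it maps over $W_k$.}

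Choose $k_1\geq1$ such that $\pi_i\Theta_{k_1}\to\pi_i\Theta_0$ is trivial for $i\leq N$. Then choose $k\geq k_1$ such that $\pi_0\Theta_k\to\pi_0\Theta_{k_1}$ is trivial. The map $\Theta_k\to\Theta_0$ now lands in one component, and is trivial on $\pi_1,\dots,\pi_N$ at every base point.

Let $\mathcal M$ be the space of maps $S_k\to U_k$ over $W_k$. Consider the composite
$$\mathcal M\longrightarrow\lim_{\lambda}\Gamma\big(Z_k^{h(\lambda)};F\big)\longrightarrow\Theta_k\longrightarrow\Theta_0\longrightarrow\lim_\lambda|K|/D_{h(\lambda)},$$
whose second term is the space of maps $S_k\to U_\infty$ over $W_\infty$. Since every $D_\sigma$ is contractible, the last term is equivalent to $\lim_\lambda|K|=\Map(|J|,|K|)$, and the composite is the map induced by $\theta$. So $\theta$ sends $\mathcal M$ into the component of $\theta(\phi_0)$, and is trivial on $\pi_i(\mathcal M,\phi_0)$ for $1\leq i\leq N$.

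{\bf Step 3}: {\it arbitrary maps.}

The space $\mathcal M$ is the fiber of $\Map(S_k,U_k)\to\Map(S_k,W_k)$ over $u\phi_0$. The complex $S_k$ has no cells in dimensions $N+2,\dots,m-1$, and $H_m(S_k)$ is generated by spheres. Hence a map $S_k\to W_k$ is determined up to homotopy by its effect on $\pi_m$. So a map $\phi$ as in (1) lifts to $\mathcal M$, which proves (1). For $1\leq i\leq N$ we have
$$\pi_i\Map(S_k,W_k)=H^{m-i}(S_k;\Z[\Lambda_k])=0,$$
so $\pi_i\mathcal M\to\pi_i\Map(S_k,U_k)$ is surjective. This proves (2).
\end{proof}

The next lemma will supply the hypothesis of Lemma \ref{dec}\,(1). Following the idea of \cite{CV0}, we encode a combinatorial structure in Postnikov invariants. The structure is the orbit of a well-ordering; for finite sets compare \cite{CGV2}.

\begin{lemma}\label{gad}
Let $E_1$ be a simply-connected $N_1$-truncated $G$-space, where $N_1>m$. Let $\Lambda$ be a nonempty $G$-set, and let $u:E_1\to K(\Z[\Lambda],m)$ be a $G$-map which is surjective on $\pi_m$. Then there is a $12N_1$-truncated $G$-space $E'$ with $P_{N_1}E'=E_1$ and with the following property. Every automorphism $f$ of the graded group $\pi_{\geq m}E'$ that preserves Whitehead products satisfies
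$$u_*f=\epsilon g\,u_*\quad\text{on }\pi_mE',$$
for some $g\in G$ and some automorphism $\epsilon$ of $\Z[\Lambda]$ which multiplies each basis element by $\pm1$.
\end{lemma}
\begin{proof}
Choose a well-ordering of $\Lambda$. Give $G\times\Lambda$ the diagonal action and the $G$-invariant partial order
$$(g,y)\leq(g',y')\iff g=g'\ \text{ and }\ g^{-1}y\leq g^{-1}y'.$$
Put $B_0=\Lambda$ and $B_1=B_2=B_3=G\times\Lambda$. Define $G$-invariant relations $\Delta_{ab}\subset B_a\times B_b$ as follows: $\Delta_{01}$ consists of the pairs $(y,(g,y))$, both $\Delta_{12}$ and $\Delta_{13}$ are equality, and $\Delta_{23}$ is the partial order. Let
$$\beta_{ab}:\Z[B_a]\otimes\Z[B_b]\longrightarrow\Z[\Delta_{ab}]$$
send $\xi\otimes\eta$ to $(\xi,\eta)$ if this pair belongs to $\Delta_{ab}$, and to $0$ otherwise. Put $m_0=m$ and $m_a=2^aN_1$ for $a=1,2,3$. Define $E'$ as the fiber of the $G$-map
$$E_1\times\prod_{a=1}^3K(\Z[B_a],m_a)\longrightarrow\prod_{ab\in\{01,12,13,23\}}K(\Z[\Delta_{ab}],m_a+m_b)$$
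given by $u$ and the cup products associated with the $\beta_{ab}$.

The new homotopy groups are $\Z[B_a]$ in degree $m_a$ and $\Z[\Delta_{ab}]$ in degree $m_a+m_b-1$. These seven degrees are distinct and lie between $N_1+1$ and $12N_1$. For $x\in\pi_{m_a}E'$ and $x'\in\pi_{m_b}E'$, the Whitehead product $[x,x']$ is the obstruction to lifting the product of their images over the top cell of $S^{m_a}\times S^{m_b}$. It therefore equals $\pm\beta_{ab}(x\otimes x')$, with $u_*x$ in place of $x$ when $a=0$. In particular, $[x,x']=0$ if and only if no element of the first support is related to an element of the second.

By $\Delta_{12}$, the annihilators in $\Z[B_1]$ of subsets of $\Z[B_2]$ are exactly the subgroups spanned by subsets of $B_1$. The map $f$ permutes the minimal nonzero ones, so it is a signed permutation on $\Z[B_1]$. The same holds on $\Z[B_2]$ and $\Z[B_3]$, and by $\Delta_{12}$ and $\Delta_{13}$ the three underlying permutations coincide. By $\Delta_{23}$, this permutation is an automorphism of the poset $G\times\Lambda$. It carries the chain $\{1\}\times\Lambda$ onto some chain $\{g\}\times\Lambda$. An isomorphism between well-ordered sets is unique, so it sends $(1,y)$ to $(g,gy)$ for all $y$.

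For $x\in\pi_mE'$, the relation $\Delta_{01}$ now gives
\begin{align*}
y\in\supp(u_*x)&\iff[x,(1,y)]\neq0\\
&\iff[fx,(g,gy)]\neq0\iff gy\in\supp(u_*fx).
\end{align*}
Thus $f$ maps $\ker u_*$ onto itself, and the induced automorphism of $\Z[\Lambda]$ sends each $y$ to $\pm gy$.
\end{proof}

\section{Determination of the self-homotopy equivalences}

We first combine the two constructions into one step of a Postnikov tower.

\begin{lemma}\label{step}
Let $j:Y\to E$ be a map of simply-connected $N$-truncated spaces, where $N\geq2$ and $E$ is a $G$-space. There are $N'>N$ and an $N'$-truncated $G$-space $E'$ with $P_NE'=E$ such that the pullback $j':Y'=Y\times_EE'\to E'$ has the following properties.
\begin{enumerate}
\item $P_NY'=Y$, the map $j'$ is an isomorphism on $\pi_{>N}$, and $G$ acts faithfully on $\pi_{>N}E'$.
\item For every self-equivalence $f$ of $Y'$ there is $g\in G$ with $j\circ P_Nf\simeq g\circ j$.
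\item $P_N:\pi_i(\Map(Y',E'),j')\to\pi_i(\Map(Y,E),j)$ is trivial for all $i\geq1$.
\end{enumerate}
If $G$ is finite and $E$ has finitely generated homotopy groups, then so does $E'$.
\end{lemma}
\begin{proof}
Choose a simplicial complex of dimension at most $N+1$ with an $(N+1)$-connected map to $E_{hG}$, and let $K$ be its universal cover. Then $G$ acts freely on the vertices of $K$, and $P_N|K|=E$ as $G$-spaces. Under the finiteness hypothesis we take $K$ finite. Choose also a simplicial complex $J$ of dimension at most $N+1$ with an $(N+1)$-connected map $|J|\to Y$. After subdividing $J$, the composite $|J|\to Y\to E$ lifts up to homotopy to a simplicial map $h:J\to K$.

Take $k$ as in Lemma \ref{dec}, choose $N_1>\dim S_k+N$, and put $E_1=P_{N_1}U_k$. Then $P_NE_1=E$, and $u$ factors equivariantly through $E_1$. Let $E'$ be given by Lemma \ref{gad} with $\Lambda=\Lambda_k$. The finiteness assertion follows from the construction. The maps $Y'\to Y$ and $E'\to E$ have the same $N$-connected fiber, and $\pi_mE'$ surjects onto the faithful module $\Z[\Lambda_k]$. This gives (1).

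Let $j_1:Y_1=Y\times_EE_1\to E_1$ be the $N_1$-th Postnikov section of $j'$. The maps $S_k\to|J|\to Y$ and $\phi_0$ define a map $s:S_k\to Y_1$ for which $j_1s$ is induced by $\phi_0$. Under the equivalence $\Map(Y,E)\simeq\Map(|J|,E)$, the map $P_N$ on $\Map(Y_1,E_1)$ becomes the composite
\begin{equation}\label{fac}
\Map(Y_1,E_1)\xrightarrow{\ s^*\ }\Map(S_k,E_1)\longrightarrow\Map(|J|,E).
\end{equation}
By the choice of $N_1$, the map $\Map(S_k,U_k)\to\Map(S_k,E_1)$ is $(N+1)$-connected. Its composite with the second arrow of (\ref{fac}) factors through $\theta$. Since $\Map(Y,E)$ is $N$-truncated, Lemma \ref{dec}\,(2) proves (3).

For (2), put $f_1=P_{N_1}f$. Through $j'$, the map $f$ induces an automorphism of $\pi_{\geq m}E'$ preserving Whitehead products. Let $\epsilon$ and $g$ be as in Lemma \ref{gad}. Reflecting the appropriate sphere factors gives a self-equivalence of $U_k$ over $|K|$ which realizes $\epsilon$, and hence a self-equivalence $e$ of $E_1$ over $E$. Put
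$$\psi=g^{-1}e\,j_1f_1:Y_1\longrightarrow E_1.$$
Then $u\psi$ and $uj_1$ agree on $\pi_m$. Lifting $\psi s$ to $U_k$ and applying Lemma \ref{dec}\,(1) and (\ref{fac}), we obtain $P_N\psi\simeq j$. As $P_N\psi\simeq g^{-1}\circ j\circ P_Nf$, this proves (2).
\end{proof}

The space $Y'$ has many new self-equivalences of its own. They are removed by the next step.

\begin{proof}[Proof of Theorem \ref{rigid}]
Put $G=\pi_1D$, let the $G$-space $E_0$ be the universal cover of $D$, and lift $Y\to D$ to $j_0:Y_0=Y\to E_0$. Iterating Lemma \ref{step}, we obtain integers $N=N_0<N_1<\cdots$ and maps $j_s:Y_s\to E_s$ of $N_s$-truncated spaces, each the Postnikov section of the next. Let $j:X\to E_\infty$ be the limit and put $D_\infty=(E_\infty)_{hG}$. Then
$$X=Y\times_DD_\infty,\qquad P_{N_s}X=Y_s,\qquad\Map(X,E_\infty)=\lim_s\Map(Y_s,E_s).$$
The finiteness assertion follows from that of Lemma \ref{step}.

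By Lemma \ref{step}\,(3), the towers $\{\pi_i(\Map(Y_s,E_s),j_s)\}_s$ have trivial transition maps for $i\geq1$, so their $\lim$ and $\lim^1$ vanish. The Milnor sequences \cite[IX.3.1]{BK} give two conclusions. The component of $j$ in $\Map(X,E_\infty)$ is contractible, and any map whose Postnikov sections are homotopic to the $j_s$ belongs to this component.

Let $f$ be a self-equivalence of $X$. By Lemma \ref{step}\,(2), there are $g_s\in G$ with $j_s\circ P_{N_s}f\simeq g_sj_s$. For $s\geq1$ this implies $g_sj_1\simeq g_1j_1$, and so $g_s=g_1$ by Lemma \ref{step}\,(1). Hence $jf\simeq g_1j$. Lemma \ref{step}\,(1) also shows that the maps $gj$, for $g\in G$, lie in distinct components.

Since $X$ is simply-connected, $\Map(X,D_\infty)=\Map(X,E_\infty)_{hG}$. It follows that $\aut(X)\to\Map(X,D_\infty)$ lands in a single component, and that this component is contractible. Therefore
$$\aut_{D_\infty}(X)\simeq\aut(X).$$
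Finally, write $\Map_D$ for spaces of maps over $D$. Since $X=Y\times_DD_\infty$, $P_NX=Y$, and $Y$ and $D$ are $N$-truncated, we have
$$\Map_{D_\infty}(X,X)\simeq\Map_D(X,Y)\simeq\Map_D(Y,Y).$$
So pullback is an equivalence of monoids $\Map_D(Y,Y)\to\Map_{D_\infty}(X,X)$, with inverse $P_N$. Passing to invertible components completes the proof.
\end{proof}

To apply Theorem \ref{rigid}, we express a given action in the form $\pi_0\aut_D(Y)\to\E(Y)$.

\begin{lemma}\label{act}
Let $N\geq n\geq2$, let $Y$ be $(n-1)$-connected and $N$-truncated, and let $\varphi:G\to\E(Y)$ be a homomorphism. Suppose that either
\begin{enumerate}
\item $\varphi$ comes from an action of $G$ on $Y$, or
\item $H^i(Y;\pi_iY)=0$ for $2n\leq i\leq N$.
\end{enumerate}
Then there are a simply-connected $X$ with $P_NX=Y$ and an isomorphism $\E(X)\cong G$ under which $P_N:\E(X)\to\E(Y)$ is $\varphi$. In case {\rm(1)} we have $\aut(X)\simeq G$. If $G$ is finite and $Y$ is of finite type, then $X$ is of finite type.
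\end{lemma}
\begin{proof}
In case (1), apply Theorem \ref{rigid} with $D=Y_{hG}$. Then $Y$ is the universal cover of $D$, and $\aut_D(Y)\simeq G$.

In case (2), let $p:Y\to\overline Y=P_{2n-1}Y$. The pointed self-equivalences satisfy $\pi_i\aut_*(\overline Y)=0$ for $i\geq n$, because $\widetilde H^{t-i}(\overline Y;\pi_t\overline Y)=0$ for all $t$. Put
$$B=B\aut_*(\overline Y)\times_{B\E(\overline Y)}BG,$$
and let $\overline Y\to D\to B$ be the associated fibration. Then $\pi_1B=G$ and $B$ is $n$-truncated, so $D$ is $\min\{N,2n-1\}$-truncated. As $Y$ is $(n-1)$-connected,
$$\Map_D(\overline Y,\overline Y)\simeq\Map_D(Y,\overline Y)\simeq\Map(Y,\Omega B)\simeq\Omega B.$$
Here $\Omega B$ acts on $\overline Y$ by monodromy, so the maps $Y\to\overline Y$ in the component of $g\in G$ are homotopic to $p\varphi(g)$.

The fiber of $\Map_D(Y,Y)\to\Map_D(Y,\overline Y)$ over such a map is its space of lifts through $p$. This is nonempty, since $\varphi(g)$ is a lift. It is connected, since the obstructions to a homotopy between two lifts lie in the groups in (2). Hence $P_{2n-1}$ induces an isomorphism of monoids $\pi_0\Map_D(Y,Y)\cong G$, under which the forgetful map is $\varphi$. Now apply Theorem \ref{rigid}.

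In both cases, $D$ has finite fundamental group and finitely generated homotopy groups when $G$ is finite and $Y$ is of finite type.
\end{proof}

Recall that $H_i(X)\cong H_i(P_NX)$ naturally for $i\leq N$. The remaining results on modules now follow.

\begin{proof}[Proof of Theorem \ref{crit}]
(1) Necessity is clear. Conversely, given $Y$, the space $P_NY$ is $(n-1)$-connected and has no homology in degrees $2n-1,\dots,N$. By the universal coefficient theorem, Lemma \ref{act}\,(2) applies to it.

(2) Let $G$ be an additive subgroup of order $4$ of $\F_8$, acting on $A=\F_8^2$ by $t\cdot(x,y)=(x+ty,y)$. Suppose that $X$ realizes $A$ in degree $n$ with $N=n+2$. Then the Moore space $C=M(A,n)$ has an $(n+2)$-connected map to $X$. Since $\dim C=n+1$, we have $\E(C)\cong\E(P_{n+1}C)\cong\E(P_{n+1}X)$. The mod $2$ Moore spectrum has endomorphism ring $\Z/4$, so stabilization lifts the representation $G\to GL_6(\F_2)$ to $GL_6(\Z/4)$.

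That such lifts can fail to exist is classical \cite{Sah}; we check this case directly. The lift of $t\neq0$ has the form
$$\begin{pmatrix}1+2a&b\\2c&1+2d\end{pmatrix}$$
with $3\times3$ blocks, where $b$ is invertible. Its square is the identity, which gives $c\equiv0$ and $b\equiv ab+bd$ modulo $2$. Multiplying by $b^{-1}$ and taking traces, we obtain $\tr a+\tr d\equiv1$. So the lift has determinant $-1$. This cannot hold for all three nonzero elements of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (a), $M$ is the reduced homology of a wedge $Y$ of $G$-spaces $V_+\wedge M(C,i)$. In case (c), the $G$-space $Y=K(M_{N-1},N-1)\vee K(M_N,N)$, with $M_1=0$, has the required homology through degree $N$. Indeed, $H_{i+1}(K(A,i))=0$ for $i\geq2$. In both cases apply Lemma \ref{act}\,(1) to $P_NY$.

In case (b) we may assume $N\geq n$. For $i\geq3$ there is an exact sequence \cite{Ba}
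$$0\to\mathrm{Ext}(A,A/2A)\to[M(A,i),M(A,i)]\to\mathrm{Hom}(A,A)\to0.$$
Its first term is the group of homomorphisms from $\{a\in A\mid2a=0\}$ to $A/2A$, which vanishes for $A=M_i$. So $G$ acts up to pointed homotopy on each $M(M_i,i)$, and hence on their wedge $Y$. Apply Lemma \ref{act}\,(2) to $P_NY$, as in the proof of Theorem \ref{crit}\,(1).

In all cases, the last assertion follows from that of Lemma \ref{act}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co}]
For (1), apply Lemma \ref{act}\,(1) to $Y=\prod_{i=2}^NK(M_i,i)$. For (2), let $D$ be the given space and increase $N$ so that $D$ is $N$-truncated. Theorem \ref{rigid} for $Y=*$ gives an $N$-connected $X$ with $B\aut(X)\simeq B\aut_D(*)\simeq D$.
\end{proof}

The last proof is independent of Sections 3 and 4. As in \cite{CV1}, the group appears as the stabilizer of a family of forms. As in \cite{Oka}, the first homology group lies in degree $2p-2$, and as in \cite{BLY}, a gap in the degrees allows us to stop at a finite dimension.

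\begin{proof}[Proof of Theorem \ref{fin}]
By \cite{Fr,Sa}, there is a nonempty graph $\mathcal G$ with automorphism group $G$, finite if $G$ is finite. Let $V$ be its vertex set, and put $q=2p-2\geq12$, $A=\F_p[V]$ and $W=K(A,q)$. Cohomology has coefficients in $\F_p$.

By Cartan's computation \cite{Car}, $H^*(K(\F_p,q))$ is free graded-commutative on certain admissible Steenrod monomials applied to the fundamental class. A monomial with $l$ reduced powers contains at most $l+1$ Bocksteins, and $\mathcal P^s$ has degree $sq$. Moreover, $H^*(W)$ is the inverse limit of the cohomology for the finite-dimensional subspaces of $A$. Hence
\begin{equation}\label{gap}
H^i(W)=0\quad\text{unless } i=aq+b\text{ with }0\leq b\leq a.
\end{equation}
Let $x_v\in H^q(W)$ be the coordinate classes and put $y_v=\mathcal P^1x_v\in H^{2q}(W)$. These classes are algebraically independent. Define
$$\kappa=\sum_vx_v^5+\sum_vx_v^3y_v+\sum_{(v,w)}x_vy_w^2\in H^{5q}(W),$$
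where the last sum runs over ordered pairs of adjacent vertices. The sums are finite on each finite-dimensional subspace of $A$. Let $Y$ be the fiber of $\kappa:W\to K(\F_p,5q)$.

{\bf Step 1}: $\E(Y)\cong G$.

For the two-stage space $Y$, the image of $\E(Y)\to GL(A)\times\F_p^\times$ consists of the pairs $(\alpha,c)$ with $\alpha^*\kappa=c\kappa$, and the kernel is a quotient of $H^{5q-1}(W)$ \cite{Sh}. The latter group vanishes by (\ref{gap}). Since $\alpha$ acts in the same way on the $x_v$ and on the $y_v$, the condition on $(\alpha,c)$ says that $\alpha$ multiplies each of the forms
$$F_0(a)=\sum_va_v^5,\qquad F_1(a,b)=\sum_va_v^3b_v,\qquad F_2(a,b)=\sum_{(v,w)}a_vb_w^2$$
by $c$. The Hessian of $F_0$ at $a$ is the bilinear form $20\sum_va_v^3b_vb'_v$, whose rank is the size of the support of $a$. So $\alpha(v)=\lambda_v\sigma(v)$ for a permutation $\sigma$ of $V$ and units $\lambda_v$. The forms $F_0$ and $F_1$ give $\lambda_v^5=c=\lambda_v^4$, so $\lambda_v=c=1$. Then $F_2$ shows that $\sigma$ is an automorphism of $\mathcal G$. Conversely, every automorphism of $\mathcal G$ fixes $\kappa$.

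{\bf Step 2}: {\it passage to a finite-dimensional complex.}

Below degree $6q-1$, the reduced cohomology of $K(\F_p,5q-1)$ lies in degrees $5q-1$ and $5q$. By (\ref{gap}) and the Serre spectral sequence, $H^i(Y)=0$ for $5q+6\leq i\leq6q-2$. The reduced integral homology of $Y$ is $p$-primary torsion, so
$$H_i(Y;\Z)=0\quad\text{for }5q+5\leq i\leq5q+9.$$
Let $X\to Y$ be the stage of a homology decomposition \cite[Section 4.H]{Ha} which carries the homology through degree $5q+4$. Then $X$ is $(q-1)$-connected of dimension at most $5q+5=10p-5$, and it can be taken finite when $V$ is finite. The map $X\to Y$ is $(5q+9)$-connected. Therefore $Y=P_{5q-1}X$ and
$$[X,X]\cong[X,Y]\cong[Y,Y].$$
This bijection is induced by the functor $P_{5q-1}$, so $\E(X)\cong\E(Y)\cong G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCG} A. Bahri, M. Bendersky, F. R. Cohen and S. Gitler, {\it The polyhedral product functor: a method of decomposition for moment-angle complexes, arrangements and related spaces}, Adv. Math. 225 (2010), 1634--1668.

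\bibitem{BLY} Y. Bai, X. Liu and C. Yang, {\it Realization of permutation modules as homology of CW-complexes}, arXiv:2610.04516.

\bibitem{BLZ} Y. Bai, X. Liu and J. Zha, {\it On the rational realization of even-dimensional spheres and products of Eilenberg--MacLane spaces as classifying spaces}, arXiv:2609.04285.

\bibitem{Ba} M. G. Barratt, {\it Track groups II}, Proc. London Math. Soc. (3) 5 (1955), 285--329.

\bibitem{MB} M. Benkhalifa, {\it Every group is the group of self homotopy equivalences of finite dimensional CW-complex}, arXiv:2110.13888.

\bibitem{BK} A. K. Bousfield and D. M. Kan, {\it Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{Ca} G. Carlsson, {\it A counterexample to a conjecture of Steenrod}, Invent. Math. 64 (1981), 171--174.

\bibitem{Car} H. Cartan, {\it Alg\`ebres d'Eilenberg--MacLane et homotopie}, S\'eminaire Henri Cartan 7, 1954/55.

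\bibitem{CGV1} C. Costoya, R. Gomes and A. Viruel, {\it Realization of permutation modules via Alexandroff spaces}, arXiv:2308.16675.

\bibitem{CGV2} C. Costoya, R. Gomes and A. Viruel, {\it Rigidifying simplicial complexes and realizing group actions}, arXiv:2509.09646.

\bibitem{CV0} C. Costoya and A. Viruel, {\it Every finite group is the group of self-homotopy equivalences of an elliptic space}, Acta Math. 213 (2014), 49--62.

\bibitem{CV1} C. Costoya and A. Viruel, {\it On the realizability of group actions}, arXiv:1511.06322.

\bibitem{Fr} R. Frucht, {\it Herstellung von Graphen mit vorgegebener abstrakter Gruppe}, Compositio Math. 6 (1939), 239--250.

\bibitem{G2} T. G. Goodwillie, {\it Calculus II: Analytic functors}, $K$-Theory 5 (1992), 295--332.

\bibitem{G3} T. G. Goodwillie, {\it Calculus III: Taylor series}, Geom. Topol. 7 (2003), 645--711.

\bibitem{Ha} A. Hatcher, {\it Algebraic topology}, Cambridge University Press, 2002.

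\bibitem{Jo} B. Johnson, {\it The derivatives of homotopy theory}, Trans. Amer. Math. Soc. 347 (1995), 1295--1321.

\bibitem{DK} D. W. Kahn, {\it Realization problems for the group of homotopy classes of self-equivalences}, Math. Ann. 220 (1976), 37--46.

\bibitem{LS} G. Lupton and S. B. Smith, {\it Realizing spaces as classifying spaces}, arXiv:1502.05625.

\bibitem{Lu} J. Lurie, {\it Higher topos theory}, Ann. of Math. Studies 170, Princeton University Press, 2009.

\bibitem{Mi} H. Miller, {\it The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. 120 (1984), 39--87.

\bibitem{Oka} S. Oka, {\it Finite complexes whose self-homotopy equivalences form cyclic groups}, Mem. Fac. Sci. Kyushu Univ. Ser. A 34 (1980), 171--181.

\bibitem{Sa} G. Sabidussi, {\it Graphs with given infinite group}, Monatsh. Math. 64 (1960), 64--67.

\bibitem{Sah} C.-H. Sah, {\it Cohomology of split group extensions II}, J. Algebra 45 (1977), 17--68.

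\bibitem{Sh} W. Shih, {\it On the group $\mathcal E[X]$ of homotopy equivalence maps}, Bull. Amer. Math. Soc. 70 (1964), 361--365.

\end{thebibliography}

\end{document}
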